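\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{noitemsep}
\usepackage[colorlinks]{hyperref}

\newcommand{\Oscr}{\mathcal{O}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\hq}{/\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
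\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Serre's theorem for affine stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that a pointed connected affine stack with bounded cohomology in characteristic $p$ either is
aspherical or has infinitely many nonzero homotopy group schemes, and we bound the gaps between them.
No finite type hypothesis is needed. It follows that every Calabi--Yau variety of dimension at least
two in characteristic $p$ has infinitely many nonzero unipotent homotopy group schemes.
\end{abstract}

\section{Introduction}

Let $k$ be a field of characteristic $p>0$ and let $A$ be an augmented cosimplicial commutative
$k$-algebra with $H^0(A)=k$. In~\cite{toen}, To\"en attaches to $A$ a pointed connected higher stack
$\Spec A$, called an affine stack, whose homotopy sheaves are unipotent affine group schemes. For the
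cochains on a simply connected space of finite type, these are the $p$-completed homotopy groups of
the space. For $A=\RG(S,\Oscr)$, where $S$ is a pointed $k$-scheme with $H^0(S,\Oscr)=k$, they are the
unipotent homotopy group schemes $\pi_i^\U(S)$ of Mondal and Reinecke~\cite{mr}, which extend Nori's
unipotent fundamental group scheme to higher degrees.

A basic theorem of Serre~\cite{serre}, extended to odd primes by Umeda~\cite{umeda}, says that a simply
connected finite complex with nonzero reduced mod $p$ cohomology has infinitely many nonzero
$p$-completed homotopy groups. McGibbon--Neisendorfer~\cite{mn} and Lannes--Schwartz~\cite{ls} proved
stronger forms using Miller's solution~\cite{miller} of the Sullivan conjecture and the methods behind
it, and F\'elix--Halperin--Lemaire--Thomas~\cite{fhlt} gave an approach through loop space homology.

Much less is known for schemes. Mondal and Reinecke show that curves and abelian varieties have no
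higher unipotent homotopy. For a Calabi--Yau variety of dimension $n$, they identify $\pi_n^\U$ with the
dual of the Artin--Mazur formal group, and for $n\geq 3$ they compute $\pi_{n+1}^\U$, which vanishes if
$p$ is odd. They raise the problem of going further~\cite[Sec.~1]{mr}. Their comparison with \'etale
homotopy theory reduces the ordinary case to the homotopy groups of spheres, but in the remaining cases
the $p$-adic \'etale homotopy type is trivial. The first qualitative question is whether Serre's theorem
holds for affine stacks. We have not seen this question recorded in the literature, and to our knowledge
it has remained open. In this paper, we answer it. For $n\geq 2$, set
\[
D_n=2(1+p+\cdots+p^{n-2}).
\]

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:main_intro}
Let $X$ be a pointed connected affine stack over $k$ such that $H^j(X,\Oscr)\neq 0$ for at most $c$
values of $j$. If $\pi_nX\neq 0$ for some $n\geq 2$, then $\pi_iX\neq 0$ for some $i$ with
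\[
n<i<cD_n.
\]
In particular, either $X\simeq B\pi_1X$ or $\pi_iX\neq 0$ for infinitely many $i$.
\end{theorem}

The fundamental group is arbitrary and the cohomology groups may be infinite-dimensional, so the theorem
applies to every quasicompact quasiseparated pointed $k$-scheme $S$ with $H^0(S,\Oscr)=k$. The bound
is sharp for $n=2$ (Example~\ref{ex:cp}). We do not know a reference for a bound depending only on $p$,
$n$, and $c$ even in the case of simply connected finite complexes. In characteristic $0$ the theorem is
false, as $K(\Ga,3)$ shows.

For proper schemes, the part of unipotent homotopy theory that \'etale homotopy theory does not see is
the nonreduced structure of the $\pi_i^\U$. This part satisfies the same dichotomy on its own.

\begin{theorem}[Theorem~\ref{thm:nonreduced}]
In the situation of Theorem~\ref{thm:main_intro}, suppose that $k$ is perfect and that $H^*(X,\Oscr)$ is
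finite-dimensional. If $\pi_nX$ is nonreduced for some $n\geq 2$, then $\pi_iX$ is nonreduced for some
$i$ with $n<i<cD_n$.
\end{theorem}

\begin{corollary}[Corollary~\ref{cor:varieties}]
Let $S$ be a Calabi--Yau variety of dimension $n\geq 2$ over an algebraically closed field of
characteristic $p$. Then $\pi_i^\U(S)\neq 0$ for infinitely many $i$. If Frobenius is zero on
$H^n(S,\Oscr)$, then infinitely many of these group schemes are nonreduced.
\end{corollary}

Hall and Rydh determined in~\cite{hr} which algebraic groups have finite cohomological dimension. Our
last result reduces the same problem for higher groups with affine homotopy sheaves to the case of
ordinary group schemes.

\begin{theorem}[Theorem~\ref{thm:gerbes}]
Let $k$ be perfect and let $X$ be a pointed connected truncated stack whose homotopy sheaves are affine
group schemes. Then $X$ has cohomological dimension at most $d$ if and only if $B\pi_1X$ does and
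$\pi_iX$ is of multiplicative type for all $i\geq 2$.
\end{theorem}

The topological proofs do not carry over directly. Serre compares Poincar\'e series, which requires
finite-dimensional cohomology groups. This fails for $K(\Ga,n)$, and it need not survive passage to a
universal cover. Miller's theorem rests on the theory of unstable modules over the Steenrod algebra,
where $P^0=1$. On $H^*(X,\Oscr)$ the operation $P^0$ is the Frobenius, which may be zero.

We argue instead with a single cohomology class. Suppose that $X$ is simply connected. Boundedness of
the cohomology makes the base point of $X$ descendable. Hence, a class on the cover $\tau_{\geq n}X$ has
vanishing $c$th power as soon as it restricts to zero on the fiber $\Omega\tau_{<n}X$. We show that this
fiber has no nonzero primitive classes of degree $D_n$, while $K(\pi_nX,n)$ always has one which is not
nilpotent. The $c$th power of the latter class must then be killed by a higher homotopy group. Gaps in
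the degrees of primitives, measured by digit sums, were used by Cl\'ement and
Scherer~\cite[Prop.~3.5]{cs} for finite type $H$-spaces at the prime $2$. We establish such gaps at all
primes and in infinite type by means of Browder's biprimitive forms~\cite{browder}.

We leave the following questions open. In each, $X$ is a simply connected affine stack with bounded
cohomology which is not a point.
\begin{enumerate}
\item[(a)] Do infinitely many of the $\pi_iX$ have nonzero $p$-torsion, as~\cite{mn} shows for spaces?
\item[(b)] Are the gaps between consecutive nonzero homotopy group schemes of $X$ bounded?
\item[(c)] Is the space of pointed maps $B\alpha_p\to X$ contractible?
\end{enumerate}

\paragraph{Outline.}
Section~\ref{sec:descent} recalls affine stacks and extracts the consequence of descendability that we
need. Section~\ref{sec:hopf} is pure algebra, and it is applied to truncated group stacks in
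Section~\ref{sec:em}. We prove the main theorem in Section~\ref{sec:gaps}. Nonreducedness and
cohomological dimension are treated in Sections~\ref{sec:frobenius} and~\ref{sec:gerbes}.

\section{Affine stacks and descendability}\label{sec:descent}

Throughout, $k$ is a field of characteristic $p>0$. A stack is a hypercomplete fpqc sheaf of spaces on
affine $k$-schemes, with the set-theoretic conventions of~\cite{toen}. We write $\Oscr(X)=\RG(X,\Oscr)$
and $H^*(X)=H^*(X,\Oscr)$. For a pointed connected stack $X$, we let $\tau_{\geq n}X$ be the fiber of the
truncation $X\to\tau_{<n}X$ and we put $\widetilde X=\tau_{\geq 2}X$. Unipotent group schemes are affine,
but not necessarily of finite type.

Affine stacks are those of the form $\Spec A$, where $A$ is a cosimplicial commutative $k$-algebra or,
equivalently, a coconnective derived commutative $k$-algebra~\cite{mm}. We use two results of To\"en.
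\begin{enumerate}
\item[(T1)] Maps from a stack $Z$ to $\Spec A$ correspond to maps $A\to\Oscr(Z)$, and
$\Oscr(\Spec A)\simeq A$; see~\cite[Sec.~2.2]{toen}.
\item[(T2)] If $A$ is augmented and $H^0(A)=k$, then $\Spec A$ is connected and its homotopy sheaves are
unipotent group schemes. Conversely, a pointed connected stack whose homotopy sheaves are unipotent group
schemes is affine; see~\cite[Thms.~2.4.1 and~2.4.5]{toen}.
\end{enumerate}
By (T1), the K\"unneth formula holds for affine stacks. Applying it to $X\times\Spec(k\oplus V)$ gives
$H^*(X,V\otimes\Oscr)\cong H^*(X)\otimes V$ for every affine stack $X$ and vector space $V$.

\begin{lemma}\label{lem:fiber}
Let $X$ be a pointed connected affine stack and let $Z\to X$ be a map from an affine stack. Its fiber is
the affine stack $\Spec(\Oscr(Z)\otimes_{\Oscr(X)}k)$.
\end{lemma}

\begin{proof}
Over a coconnective $\mathbf{E}_\infty$-ring whose $H^0$ is a field, a tensor product of coconnective
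modules is coconnective~\cite[Prop.~4.8]{as}. Thus $\Oscr(Z)\otimes_{\Oscr(X)}k$ is a pushout of
coconnective derived rings, and $\Spec$ takes pushouts to pullbacks.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $X$ be a pointed connected affine stack. If $H^j(X)=0$, then $H^j(\widetilde X)=0$.
\end{lemma}

\begin{proof}
Let $\pi=\pi_1X$. The regular representation of $\pi$ is the filtered union of its finite-dimensional
subrepresentations $V$, each of which is an iterated extension of trivial ones. So the $\Oscr(B\pi)$-module
$k\simeq\colim_V\RG(B\pi,V)$ is a filtered colimit of iterated extensions of copies of $\Oscr(B\pi)$. By
Lemma~\ref{lem:fiber}, $\Oscr(\widetilde X)\simeq\Oscr(X)\otimes_{\Oscr(B\pi)}k$ is a filtered colimit of
iterated extensions of copies of $\Oscr(X)$.
\end{proof}

The next definition records a cohomological consequence of descendability of $\Oscr(X)\to k$ in the
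sense of Mathew~\cite{mathew}.

\begin{definition}[Index]
A pointed connected affine stack $X$ has index at most $c$ if, for every map $Z\to X$ from an affine
stack, with fiber $P$, the kernel $J$ of $H^*(Z)\to H^*(P)$ satisfies $J^c=0$.
\end{definition}

\begin{proposition}\label{prop:index}
Let $X$ be a pointed connected affine stack. If $H^j(X)\neq 0$ for at most $c$ values of $j$, then $X$ has
index at most $c$.
\end{proposition}

\begin{proof}
Let $A=\Oscr(X)$ and let $M$ be an $A$-module with $H^i(M)=0$ for $i<j$. The reduced bar complex shows
that the spectral sequence
\[
\Tor^{H^*(A)}_s(k,H^*(M))^t\Longrightarrow H^{t-s}(k\otimes_AM)
\]
is concentrated in total degrees $t-s\geq j$. No differential can therefore hit the term
$H^j(M)$ in bidegree $(s,t)=(0,j)$, and $H^j(M)\to H^j(k\otimes_AM)$ is injective. A $k$-linear retraction
yields a map of $A$-modules $M\to H^j(M)[-j]$ which is the identity on $H^j$, where $A$ acts on the target
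through $k$. Its fiber has the same cohomology as $M$, except that $H^j$ has been removed.

Starting from $M=A$, we obtain a finite filtration of $A$ with at most $c$ layers, each restricted from
a $k$-module. Given $Z\to X$ with fiber $P$, extension of scalars and Lemma~\ref{lem:fiber} give a
filtration of the $\Oscr(Z)$-module $\Oscr(Z)$ with at most $c$ layers, each restricted from an
$\Oscr(P)$-module. The ideal $J$ annihilates the cohomology of each layer, so $J^c$ annihilates $H^*(Z)$.
\end{proof}

The following lemma is modeled on the mapping theorem of F\'elix and Halperin~\cite{fh}.

\begin{lemma}\label{lem:mapping}
Let $Y\to X$ be a map of pointed connected affine stacks with fiber $F$, and suppose that $F\to Y$ factors
through the base point. If $X$ has index at most $c$, then so does $Y$.
\end{lemma}

\begin{proof}
For $Z\to Y$, the factorization gives a map $Z\times_X*\simeq Z\times_YF\to Z\times_Y*$ over $Z$. Hence a
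class in $H^*(Z)$ which vanishes on $Z\times_Y*$ also vanishes on $Z\times_X*$.
\end{proof}

\section{Differential Hopf algebras}\label{sec:hopf}

In this section, a Hopf algebra is a nonnegatively graded, graded-commutative Hopf algebra $H$ over $k$
with $H^0=k$. It has finite type if each $H^j$ is finite-dimensional. Every finite subset of $H$ lies in
a finite-dimensional graded subcoalgebra, and hence in a finitely generated Hopf subalgebra. If
$H'\subseteq H$ is a Hopf subalgebra, then $H\hq H'=H\otimes_{H'}k$ is a Hopf algebra and
$H\cong H'\otimes(H\hq H')$ as graded vector spaces, by Milnor--Moore~\cite[Thm.~4.4]{milnormoore}.

For $j\geq 1$, let
\[
f_j(t)=\begin{cases}1+t^j&\text{if $j$ is odd,}\\ 1+t^j+\cdots+t^{(p-1)j}&\text{if $j$ is even.}\end{cases}
\]
The Poincar\'e series of a Hopf algebra $H$ of finite type can be written uniquely as
$\prod_{j\geq 1}f_j(t)^{a_j(H)}$ with $a_j(H)\in\bZ$. The integer $a_j(H)$ depends only on the dimensions
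of the $H^i$ for $i\leq j$.

\begin{lemma}\label{lem:exponents}
If $H$ has finite type and $H'$ is a Hopf subalgebra or a quotient Hopf algebra of $H$, then
$0\leq a_j(H')\leq a_j(H)$ for all $j$.
\end{lemma}

\begin{proof}
Suppose first that $H$ is generated by one nonzero element $x$ of degree $j>0$, necessarily primitive. If
$p$ and $j$ are odd, then the Poincar\'e series is $f_j$. Otherwise, $H$ is $k[x]/(x^{p^e})$ or $k[x]$, and
the series is $\prod_{0\leq i<e}f_{p^ij}$, with $e=\infty$ in the second case. The exponents are
nonnegative, and they can only decrease in a quotient.

In general, choose homogeneous algebra generators $x_1,x_2,\ldots$ of $H$ in order of nondecreasing
degree. The first $i$ of them generate a Hopf subalgebra $H_i$, each $H_i\hq H_{i-1}$ is generated by at
most one element, and $a_j(H)=\sum_ia_j(H_i\hq H_{i-1})\geq 0$. Comparing this chain with its image in a
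quotient of $H$ proves the claim for quotients. For a subalgebra, use $a_j(H)=a_j(H')+a_j(H\hq H')$.
\end{proof}

\begin{definition}[Avoiding a degree]
A Hopf algebra $H$ avoids an integer $D\geq 1$ if $a_D(H')=0$ for every Hopf subalgebra $H'\subseteq H$ of
finite type.
\end{definition}

\begin{remark}\label{rem:truncation}
Replacing $H'$ by the subalgebra generated by its elements of degree at most $D$ does not change
$a_D(H')$. So it is enough to test finitely generated $H'$, and the condition depends only on the product
and coproduct of $H$ in degrees at most $D$. If $H$ has finite type, then it avoids $D$ if and only if
$a_D(H)=0$.
\end{remark}

A Hopf filtration is a filtration, increasing or decreasing, which is finite in each degree and compatible
with the product, the coproduct, and the differential if there is one.

\begin{lemma}\label{lem:avoid}
Fix $D\geq 1$.
\begin{enumerate}
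\item[{\em (i)}] If $H$ avoids $D$, then $H$ has no nonzero primitive element of degree $D$.
\item[{\em (ii)}] The Hopf algebras which avoid $D$ are closed under subalgebras, quotients, tensor
products, and filtered colimits.
\item[{\em (iii)}] If $H$ has a Hopf filtration such that $\gr H$ avoids $D$, then $H$ avoids $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero primitive of degree $D$ generates a Hopf subalgebra with $a_D=1$, which proves (i). A finitely
generated Hopf subalgebra of a quotient of $H$ is contained in the image of a finitely generated Hopf
subalgebra of $H$, and similarly for tensor products and filtered colimits. Thus (ii) follows from
Lemma~\ref{lem:exponents}. For (iii), give $H'\subseteq H$ the induced filtration. Then $\gr H'$ is a Hopf
subalgebra of $\gr H$ with the same Poincar\'e series as $H'$.
\end{proof}

A differential Hopf algebra is a Hopf algebra with a differential of degree $1$ which is both a
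derivation and a coderivation. The two filtrations in the next proof are those used by
Browder~\cite{browder} to construct his biprimitive form.

\begin{proposition}\label{prop:browder}
Let $E$ be a differential Hopf algebra and let $D$ be even. If $E$ avoids $D$, then so does its
cohomology $H(E)$.
\end{proposition}

\begin{proof}
If $C\subseteq E$ is a subcoalgebra, then so is $C+dC$. Hence $E$ is a filtered union of finitely generated
differential Hopf subalgebras, and by Lemma~\ref{lem:avoid}(ii) we can assume that $E$ has finite type.
We argue by induction on $\dim E^{\leq D}$.

Any Hopf filtration of $E$ gives a spectral sequence of differential Hopf algebras $(E_r,d_r)$, graded by
total degree, which starts from $\gr E$ and converges to $H(E)$. If every $d_r$ vanishes on $E_r^{\leq D}$,
then $E$ and $H(E)$ have the same dimensions in degrees at most $D$, and we are done. Otherwise, let $r$ be
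the first index for which $d_r$ is nonzero on $E_r^{\leq D}$. Then $E_r$ agrees with $\gr E$ in degrees at
most $D$, so it avoids $D$, and all later pages have strictly smaller dimension in that range. If $H(E_r)$
avoids $D$, then the inductive hypothesis shows that all later pages do, and hence that $H(E)$ does. We
may therefore replace $E$ by $E_r$. In other words, we may assume that $E$ agrees in degrees at most $D$
with the associated graded of any given Hopf filtration of the original $E$.

We do this twice. The associated graded for the powers of the augmentation ideal is generated by
primitives, so we may assume that $E^{\leq D}$ is generated by primitives. The subalgebra generated by all
primitives is stable under $d$ and has the same cohomology as $E$ in degrees at most $D$, so we may assume
that it is all of $E$. Now filter $E$ by the spans of products of at most $s$ primitives. The $p$th power
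of a primitive is primitive, so the associated graded is generated by primitives with vanishing $p$th
powers. We have reduced to the case where $E^{\leq D}$ is generated by primitives and $x^p=0$ for every
homogeneous $x$ with $0<p|x|\leq D$.

Let $V$ be the space of primitives of degree at most $D$. We have $V^D=0$ by Lemma~\ref{lem:avoid}(i), so
$V$ is a subcomplex. Let $S(V)$ be the free graded-commutative algebra on $V$ modulo the $p$th powers of
the generators. It is a differential Hopf algebra whose primitives are exactly $V$. The nonvacuous
relations lie in even degrees and $D+1$ is odd, so the inclusion of $V$ defines a map $S(V)\to E$ in
degrees at most $D+1$, compatible with all the structure. This map is injective, since a kernel element of
least degree would be primitive, and it is surjective in degrees at most $D$. Hence $H(S(V))$ and $H(E)$
agree in degrees at most $D$.

Finally, write $V$ as a direct sum of one-dimensional complexes and complexes with basis $x$, $y=dx$. This
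decomposes $S(V)$ as a tensor product. A one-dimensional summand of degree $j\neq D$ contributes the factor
$f_j$ to the Poincar\'e series of $H(S(V))$. For a two-dimensional summand, the cohomology has basis $1$,
$x^{p-1}y$ if $|x|$ is even, and $1$, $xy^{p-1}$ if $|x|$ is odd. In both cases the second class has odd
degree, so the contribution is $f_j$ with $j$ odd. As $D$ is even, $a_D(H(E))=0$.
\end{proof}

\section{Eilenberg--Mac Lane stacks}\label{sec:em}

In this section, $k$ is algebraically closed. By a group stack we mean $G=\Omega Y$, where $Y$ is a pointed
simply connected affine stack, and by a homomorphism we mean the looping of a pointed map. The K\"unneth
formula makes $H^*(G)$ a Hopf algebra in the sense of Section~\ref{sec:hopf}.

\begin{lemma}\label{lem:leray}
Let $f\colon G\to Q$ be a homomorphism of group stacks with fiber $K=K(\pi,m)$, where $m\geq 1$, and let $D$
be even. If $H^*(Q)$ and $H^*(K)$ avoid $D$, then so does $H^*(G)$.
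\end{lemma}

\begin{proof}
The map $f$ is a base change of $*\to K(\pi,m+1)$. Since $K(\pi,m+1)$ is simply connected, the sheaf
$R^tf_*\Oscr$ on the big site of $Q$ is pulled back from $\Spec k$, and by the K\"unneth formula it is
$H^t(K)\otimes\Oscr$. The multiplicative Leray spectral sequence of $f$ therefore has the form
\[
E_2^{s,t}=H^s(Q)\otimes H^t(K)\Longrightarrow H^{s+t}(G).
\]
The external product maps $E_r\otimes E_r$ to the Leray spectral sequence of $f\times f$. It is an
isomorphism for $r=2$, and hence for all $r\geq 2$. Naturality for the multiplication of $G$ over that of
$Q$ now makes each $E_r$ a differential Hopf algebra, and shows that the filtration of $H^*(G)$ is a Hopf
filtration. The two edges of $E_2$ are Hopf subalgebras, so $E_2\cong H^*(Q)\otimes H^*(K)$ as Hopf
algebras.

By Lemma~\ref{lem:avoid}(ii) and Proposition~\ref{prop:browder}, every $E_r$ avoids $D$. In degrees at most
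$D$ we have $E_\infty=E_r$ for large $r$, so $E_\infty$ avoids $D$ by Remark~\ref{rem:truncation}. Apply
Lemma~\ref{lem:avoid}(iii).
\end{proof}

The next lemma lets us import computations from topology. We regard $\Oscr(\pi)$ as a coalgebra
coaugmented by the unit.

\begin{lemma}\label{lem:coalgebra}
Let $\pi$ and $\pi'$ be commutative unipotent group schemes and let $m\geq 1$. A map of coaugmented
coalgebras $\Oscr(\pi)\to\Oscr(\pi')$, not necessarily multiplicative, induces a map of Hopf algebras
$H^*(K(\pi,m))\to H^*(K(\pi',m))$. This is compatible with composition and filtered unions, and it extends
the usual functoriality in homomorphisms $\pi'\to\pi$.
\end{lemma}

\begin{proof}
For a finite pointed simplicial set $T$, form the simplicial group scheme $\pi\otimes\widetilde\bZ[T]$. The
cohomology of its realization is computed by the cosimplicial vector space
\[
C(\pi,T)\colon\quad [q]\longmapsto\Oscr(\pi)^{\otimes(T_q\smallsetminus *)}.
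\]
A pointed map of finite sets acts on these tensor powers through the coproduct, counit, and coaugmentation
only. Thus $C(\pi,T)$ is functorial in $T$ and in the coaugmented coalgebra $\Oscr(\pi)$, commutes with
filtered unions in the latter, and takes wedges to tensor products.

For $T=S^m$, the realization is $K(\pi,m)$. Its addition is induced by the fold map $S^m\vee S^m\to S^m$.
Its diagonal is induced, up to homotopy, by a pinch map $S^m\xleftarrow{\sim}T'\to S^m\vee S^m$ with $T'$
finite. Hence both the coproduct and the product of $H^*(K(\pi,m))$ are natural in the coaugmented
coalgebra.
\end{proof}

\begin{proposition}\label{prop:em_upper}
If $\pi$ is a commutative unipotent group scheme and $1\leq m\leq n-2$, then $H^*(K(\pi,m))$ avoids $D_n$.
\end{proposition}

\begin{proof}
Write $\pi$ as the cofiltered limit of its quotients of finite type. Each of these has a finite filtration
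whose graded pieces are subgroup schemes of $\Ga$; see~\cite[Ch.~IV, Sec.~2]{dg}. By
Lemmas~\ref{lem:avoid}(ii) and~\ref{lem:leray}, we can assume that $\pi\subseteq\Ga$.

Let $C_e\subseteq k[t]=\Oscr(\Ga)$ be the subcoalgebra of polynomials of degree less than $p^e$. It maps
isomorphically onto $k[t]/(g)$ for every additive polynomial $g$ of degree $p^e$. Taking $g=t^{p^e}-t$
shows that $C_e\cong\Oscr((\bZ/p)^e)$. So $\Oscr(\pi)$ is isomorphic either to some $C_e$ or to
$\bigcup_eC_e$. Lemmas~\ref{lem:coalgebra} and~\ref{lem:avoid}(ii) reduce us to $\pi=\bZ/p$, where
$H^*(K(\pi,m))$ is the singular cohomology of the Eilenberg--Mac Lane space with coefficients in $k$.

By Serre~\cite{serre} and Cartan~\cite{cartan}, this is the free unstable algebra on a class of degree $m$.
Its Poincar\'e series is therefore $\prod_If_{m+|I|}$, where $I$ runs over the admissible monomials in the
Steenrod algebra of excess $e(I)\leq m$ and $|I|$ is the degree; see also~\cite[Ch.~1]{schwartz}.
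For $p=2$ and $I=Sq^{s_1}Sq^{s_2}\cdots$, put $r_j=s_j-2s_{j+1}\geq 0$. Then
\[
e(I)=\sum_jr_j,\qquad m+|I|=(m-e(I))+\sum_{j\geq 1}r_j2^j.
\]
For $p$ odd and $I=\beta^{\epsilon_0}P^{s_1}\beta^{\epsilon_1}P^{s_2}\cdots$, put
$r_j=s_j-ps_{j+1}-\epsilon_j\geq 0$. Then
\[
e(I)=\sum_j\epsilon_j+2\sum_jr_j,\qquad
m+|I|=(m-e(I))+2\sum_{j\geq 0}\epsilon_jp^j+2\sum_{j\geq 1}r_jp^j.
\]
In either case, if $m+|I|$ is even, then half of it is a sum of at most $m$ powers of $p$, and so has
base $p$ digit sum at most $m$. The digit sum of $D_n/2$ is $n-1>m$. Hence $f_{D_n}$ does not occur.
\end{proof}

\begin{corollary}\label{cor:no_primitives}
Let $n\geq 2$ and let $G$ be a group stack with $\pi_iG=0$ for $i>n-2$. Then every primitive class in
$H^{D_n}(G)$ is zero.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:leray} and Proposition~\ref{prop:em_upper} to the homomorphisms
$\tau_{\leq m}G\to\tau_{\leq m-1}G$ for $1\leq m\leq n-2$. This shows that $H^*(G)$ avoids $D_n$, and
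Lemma~\ref{lem:avoid}(i) concludes.
\end{proof}

\begin{proposition}\label{prop:em_lower}
If $\pi$ is a nonzero commutative unipotent group scheme and $n\geq 2$, then $H^{D_n}(K(\pi,n))$ contains a
primitive class which is not nilpotent.
\end{proposition}

\begin{proof}
The coalgebra $\Oscr(\bZ_p)$ of locally constant functions has the basis $b_i(s)=\binom{s}{i}$ for
$i\geq 0$, with $\Delta b_i=\sum_jb_j\otimes b_{i-j}$. The subcoalgebra $\Oscr(\bZ/p)$ is spanned by the $b_i$
with $i<p$. We first factor this inclusion through maps of coaugmented coalgebras
\[
\Oscr(\bZ/p)\longrightarrow\Oscr(\pi)\longrightarrow\Oscr(\bZ_p).
\]
Choose a nonzero homomorphism $t\colon\pi\to\Ga$. The functions $1,t,\ldots,t^{p-1}$ are linearly
independent, and the first map is $b_i\mapsto t^i/i!$. Next, choose a linear functional $\lambda$ on
$\Oscr(\pi)$ with $\lambda(t)=1$ and $\lambda(t^i)=0$ for the other $0\leq i<p$. The second map is
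$g\mapsto\sum_{i\geq 0}\lambda^{*i}(g)b_i$, where $\lambda^{*i}$ is the $i$th convolution power. The sum is
finite because $\pi$ is unipotent and $\lambda(1)=0$. This is a map of coaugmented coalgebras which sends
$t^i/i!$ to $b_i$ for $i<p$.

By Lemma~\ref{lem:coalgebra}, it now suffices to find a primitive class $z\in H^{D_n}(K(\bZ/p,n))$ whose
image in $H^*(K(\bZ_p,n))$ is not nilpotent. Let $\iota$ be the fundamental class, let $Q_j$ be the Milnor
primitive of degree $2p^j-1$, and put
\[
z=Q_{n-2}\cdots Q_2Q_1\iota,
\]
so that $z=\iota$ if $n=2$. This class is primitive of degree $n+\sum_{j=1}^{n-2}(2p^j-1)=D_n$.

Let $x_1,\ldots,x_{n-1}$ be a basis of $H^1(B(\bZ/p)^{n-1};\bF_p)$ and let $u_i=\beta x_i$. The class
$\beta(x_1\cdots x_{n-1})$ is the reduction of an integral class, which defines a map
$B(\bZ/p)^{n-1}\to K(\bZ_p,n)$. The $Q_j$ are derivations with $Q_0=\beta$, $Q_jx_i=u_i^{p^j}$, and
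$Q_ju_i=0$. So $z$ pulls back to
\[
Q_{n-2}\cdots Q_1Q_0(x_1\cdots x_{n-1})=\pm\det\big(u_i^{p^j}\big)_{1\leq i\leq n-1,\ 0\leq j\leq n-2}.
\]
This is a nonzero element of the polynomial subring $\bF_p[u_1,\ldots,u_{n-1}]$, so it is not nilpotent.
\end{proof}

\section{Gaps in homotopy}\label{sec:gaps}

\begin{proposition}\label{prop:gap}
Let $k$ be algebraically closed and let $X$ be a pointed simply connected affine stack of index at most
$c$. If $\pi_nX\neq 0$, then $\pi_iX\neq 0$ for some $i$ with $n<i<cD_n$.
\end{proposition}

\begin{proof}
Let $K=K(\pi_nX,n)$ and let $q\colon\tau_{\geq n}X\to K$ be the truncation. By
Proposition~\ref{prop:em_lower}, there is a primitive class $z\in H^{D_n}(K)$ with $z^c\neq 0$.

The fiber of $\tau_{\geq n}X\to X$ is the group stack $G=\Omega\tau_{<n}X$, which has $\pi_iG=0$ for
$i>n-2$. The composite $G\to\tau_{\geq n}X\to K$ is the connecting map of the fiber sequence
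$K\to\tau_{\leq n}X\to\tau_{<n}X$. Since $X$ is simply connected, this is the looping of the $k$-invariant
$\tau_{<n}X\to K(\pi_nX,n+1)$, up to sign. So $z$ pulls back to a primitive class on $G$, which vanishes by
Corollary~\ref{cor:no_primitives}. As $X$ has index at most $c$, we find that
\[
q^*(z^c)=(q^*z)^c=0\quad\text{in }H^{cD_n}(\tau_{\geq n}X).
\]

If $\pi_iX$ vanished for all $n<i<cD_n$, then the fibers of $q$ would be $(cD_n-1)$-connected. In that case
$q^*$ would be injective in degree $cD_n$, contradicting $z^c\neq 0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a pointed connected affine stack over a field of characteristic $p$ such that $H^j(X)\neq 0$ for
at most $c$ values of $j$. If $\pi_nX\neq 0$ for some $n\geq 2$, then $\pi_iX\neq 0$ for some $i$ with
$n<i<cD_n$.
\end{theorem}

\begin{proof}
Cohomology and homotopy group schemes commute with extension of the ground field, so we can assume that $k$
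is algebraically closed. By Lemma~\ref{lem:cover} and Proposition~\ref{prop:index}, the universal cover
$\widetilde X$ has index at most $c$. Apply Proposition~\ref{prop:gap} to $\widetilde X$.
\end{proof}

\begin{example}\label{ex:cp}
Let $Y$ be a simply connected space of finite type whose mod $p$ cohomology is nonzero in $c$ degrees. The
homotopy group schemes of $\Spec C^*(Y;\overline\bF_p)$ are the profinite groups $\pi_i(Y)\otimes\bZ_p$;
see~\cite[Sec.~2.5]{toen}. Hence $\pi_n(Y)\otimes\bF_p\neq 0$ implies $\pi_i(Y)\otimes\bF_p\neq 0$ for some
$n<i<cD_n$. For $Y=\mathbf{CP}^{c-1}$ with $c\geq 2$, the first nonzero homotopy group after $\pi_2$ is in
degree $2c-1=cD_2-1$, so the bound cannot be improved for $n=2$.
\end{example}

\section{Frobenius and nonreduced homotopy}\label{sec:frobenius}

In this section, $k$ is perfect. For an affine stack $X=\Spec A$, let $\varphi$ be the Frobenius of $A$ and
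let $X_\perf=\Spec(\colim_\varphi A)$. There is a natural map $X_\perf\to X$ over $k$.

\begin{lemma}\label{lem:perfection}
Let $X$ be a pointed connected affine stack such that each $H^j(X)$ is finite-dimensional. Then
$X_\perf\to X$ admits a pointed retraction, and it identifies $\pi_i(X_\perf)$ with the reduced subscheme of
$\pi_iX$ for all $i\geq 1$.
\end{lemma}

\begin{proof}
Each $H^j(X)$ is the direct sum of a subspace on which $\varphi$ is bijective and one on which it is
nilpotent. So the composite $\lim_\varphi A\to A\to\colim_\varphi A$, where $A=\Oscr(X)$ and the limit is
derived, is an equivalence of augmented $k$-algebras. This gives the retraction.

Perfection preserves pointed connected affine stacks by (T2), and it preserves fibers of maps to such
stacks by Lemma~\ref{lem:fiber}. Applying this to iterated loop stacks shows that
$(\tau_{\geq i}X)_\perf$ is $(i-1)$-connected. The standard simplicial model shows that
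$K(\pi,i)_\perf\simeq K(\pi_\perf,i)$. Hence the fiber sequences
\[
(\tau_{\geq i+1}X)_\perf\longrightarrow(\tau_{\geq i}X)_\perf\longrightarrow K((\pi_iX)_\perf,i)
\]
form the Whitehead tower of $X_\perf$, and $\pi_i(X_\perf)\cong(\pi_iX)_\perf$. The map
$(\pi_iX)_\perf\to\pi_iX$ is surjective with reduced source, and the retraction makes it a closed
immersion. It is therefore the inclusion of the reduced subscheme.
\end{proof}

\begin{theorem}\label{thm:nonreduced}
Let $X$ be a pointed connected affine stack over a perfect field of characteristic $p$. Suppose that
$H^*(X)$ is finite-dimensional and nonzero in at most $c$ degrees. If $\pi_nX$ is nonreduced for some
$n\geq 2$, then $\pi_iX$ is nonreduced for some $i$ with $n<i<cD_n$.
\end{theorem}

\begin{proof}
We can assume that $k$ is algebraically closed. Let $B$ be the universal cover of $X_\perf$.
Lemma~\ref{lem:perfection} gives a pointed map $\widetilde X\to B$ with a pointed section. Its fiber $Y$ is a
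simply connected affine stack, and
\[
\pi_iX\cong\pi_iY\times(\pi_iX)_{\mathrm{red}}\qquad\text{for }i\geq 2.
\]
Thus $\pi_iY\neq 0$ if and only if $\pi_iX$ is nonreduced.

The fiber of $Y\to\widetilde X$ is $\Omega B$. The composite $\Omega\widetilde X\to\Omega B\to Y$ is null and
its first map has a section, so $\Omega B\to Y$ is null. Since $\widetilde X$ has index at most $c$,
Lemma~\ref{lem:mapping} shows that $Y$ does too. Apply Proposition~\ref{prop:gap} to $Y$.
\end{proof}

\begin{corollary}\label{cor:varieties}
Let $S$ be a pointed proper scheme over a perfect field $k$ of characteristic $p$ with $H^0(S,\Oscr)=k$ and
$H^1(S,\Oscr)=0$.
\begin{enumerate}
\item[{\em (i)}] If $H^j(S,\Oscr)\neq 0$ for some $j>0$, then infinitely many of the $\pi_i^\U(S)$ are nonzero.
\item[{\em (ii)}] If Frobenius is bijective on $H^*(S,\Oscr)$, then all of the $\pi_i^\U(S)$ are reduced.
Otherwise, infinitely many of them are nonreduced.
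\end{enumerate}
\end{corollary}

\begin{proof}
Let $X=\Spec\RG(S,\Oscr)$. As $\Hom(\pi_1X,\Ga)=H^1(X)=0$ and $\pi_1X$ is unipotent, $X$ is simply connected.
In (i), $X$ is not a point, so $\pi_nX\neq 0$ for some $n\geq 2$ and Theorem~\ref{thm:main} applies. For
(ii), Frobenius is bijective on $H^*(X)$ if and only if $X_\perf\to X$ is an equivalence. By
Lemma~\ref{lem:perfection}, this happens if and only if all $\pi_iX$ are reduced. If one of them is not,
then Theorem~\ref{thm:nonreduced} applies.
\end{proof}

\begin{example}
A Calabi--Yau variety $S$ of dimension $n\geq 2$ has $H^j(S,\Oscr)\cong k$ for $j=0,n$ and
$H^j(S,\Oscr)=0$ otherwise. The corollary applies, and the gap bounds hold with $c=2$. In particular, a K3
surface of height greater than $1$ over an algebraically closed field has infinitely many nonreduced
unipotent homotopy group schemes.
\end{example}

\section{Cohomological dimension of higher gerbes}\label{sec:gerbes}

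Let $X$ be a pointed connected stack such that $\pi_1X$ is an affine group scheme. Each representation $V$
of $\pi_1X$ defines a sheaf on $X$. We say that $X$ has cohomological dimension at most $d$ if $H^j(X,V)=0$
for all $V$ and all $j>d$.

\begin{theorem}\label{thm:gerbes}
Let $X$ be a pointed connected truncated stack over a perfect field of characteristic $p$ whose homotopy
sheaves are affine group schemes. The following are equivalent:
\begin{enumerate}
\item[{\em (i)}] $X$ has cohomological dimension at most $d$;
\item[{\em (ii)}] $B\pi_1X$ has cohomological dimension at most $d$, and $\pi_iX$ is of multiplicative type
for all $i\geq 2$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $M$ is of multiplicative type, then its representations have no higher cohomology. By iterating the bar
construction, we get $\RG(K(M,i)\times\Spec R,N)\simeq N$ for $i\geq 1$, every $k$-algebra $R$, and every
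$R$-module $N$. Suppose now that a map of pointed connected stacks has a simply connected truncated fiber
with homotopy sheaves of multiplicative type. The Leray spectral sequences of its relative Postnikov tower
show that it induces an isomorphism on cohomology with coefficients in any representation. Call such a map
acyclic. If $\pi_iX$ is of multiplicative type for all $i\geq 2$, then $X\to B\pi_1X$ is acyclic. So it
only remains to show that (i) forces these groups to be of multiplicative type.

As $k$ is perfect, for $i\geq 2$ we have $\pi_iX=M_i\times U_i$ with $M_i$ of multiplicative type and $U_i$
unipotent~\cite[Ch.~IV, Sec.~3]{dg}. We construct inductively acyclic maps $\tau_{\leq n}\widetilde X\to Y_n$
to affine stacks which induce the projections $\pi_iX\to U_i$ on homotopy sheaves. Take $Y_1=*$. Given
$Y_{n-1}$, acyclicity and (T1) show that the unipotent component $\tau_{<n}\widetilde X\to K(U_n,n+1)$ of
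the $k$-invariant factors through $Y_{n-1}$. We let $Y_n$ be the fiber of $Y_{n-1}\to K(U_n,n+1)$.

Take $n$ so large that $X$ is $n$-truncated. The map $\widetilde X\to X$ is a torsor under the affine group
scheme $\pi_1X$, so
\[
H^*(Y_n)\cong H^*(\widetilde X)\cong H^*(X,\Oscr(\pi_1X)).
\]
By (i), this vanishes above degree $d$. Thus $Y_n$ is a simply connected truncated affine stack with bounded
cohomology. It is a point by Theorem~\ref{thm:main}, so $U_i=0$ for all $i\geq 2$.
\end{proof}

\end{document}
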